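# Contiguous Relations, Interpolation Determinants and the Irrationality of ${}_3F_2(1)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that ${}_3F_2(1)$ is irrational for almost all rational values of its five parameters, as are the continued fractions arising from its contiguous relations. More precisely, two contiguous values satisfy no polynomial relation of bounded degree, apart from an exceptional set of parameters with a power-saving bound. Corresponding results hold for every ${}_{p+1}F_p$ at algebraic arguments in the closed unit disk, and for Mellin transforms of solutions of $G$-operators. For several one-parameter families, including Hurwitz zeta values, only $O(\log^2Q)$ of the points in $[0,1)$ with denominator at most $Q$ give a rational value. The main tool is a specialization theorem for linear difference systems.

## 1 Introduction

In 1978 Apéry [3] gave a proof of the irrationality of $\zeta(2)$ by means of a rapidly convergent continued fraction. In 1996 Rhin and Viola [21] placed his approximations in a five-parameter family, which consists essentially of the values at integer parameters of

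$$
{}_3F_2(\boldsymbol a):=\sum_{k=0}^\infty\frac{(a_0)_k(a_1)_k(a_2)_k}{k!\,(b_1)_k(b_2)_k},\qquad \boldsymbol a=(a_0,a_1,a_2;b_1,b_2).
$$

Here $(a)_k:=\Gamma(a+k)/\Gamma(a)$, and the series converges when $s(\boldsymbol a):=b_1+b_2-a_0-a_1-a_2>0$. In 2017 Ebisu and Iwasaki [12] obtained infinitely many continued fractions for the ratios ${}_3F_2(\boldsymbol a+\boldsymbol k)/{}_3F_2(\boldsymbol a)$, $\boldsymbol k\in\mathbb Z^5$, with exact error terms.

It is natural to ask whether these numbers are irrational when $\boldsymbol a$ is rational. Apéry's argument meets a basic obstacle here. The exponential rate of convergence does not depend on $\boldsymbol a$, whereas the bounds for the denominators of the approximants deteriorate as the denominator of $\boldsymbol a$ grows.

The known results concern special parameters. They come from searches for favorable recurrences [10, 18], from reductions to logarithms [4] or to beta values [24], and from recent work on individual constants such as $L(2,\chi_{-3})$ [9] and Catalan's constant [20]. The theory of $G$-functions [6] allows arbitrary rational parameters, but needs an argument close to $0$. To our knowledge, irrationality at unit argument has not been established for a set of parameters of density one.

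We call complex numbers *independent to degree $D$* over a field $K$ if they annihilate no nonzero polynomial over $K$ of total degree at most $D$.

**Theorem 1.1.** *Fix $\boldsymbol k\in\mathbb Z^5\setminus\{\boldsymbol 0\}$, an integer $D\ge1$, and a bounded set $\Omega\subset\mathbb R^5$ on which $s(\boldsymbol a)$ and $s(\boldsymbol a+\boldsymbol k)$ are positive. There are constants $C=C(\boldsymbol k,D,\Omega)$ and $\kappa=\kappa(D)>0$ such that, for every integer $q\ge1$, the numbers*

$$
{}_3F_2(\boldsymbol a),\qquad {}_3F_2(\boldsymbol a+\boldsymbol k)
$$

*are independent to degree $D$ over $\mathbb Q$ for all $\boldsymbol a\in\Omega\cap q^{-1}\mathbb Z^5$ with at most $Cq^{5-\kappa}$ exceptions. One can take $\kappa(1)=1/217$.*

If $\Omega$ has interior points, the number of vectors in question is of order $q^5$. So for almost all of them, neither the series nor the value of any given continued fraction of [12] is algebraic of degree at most $D$. In the following families there are far fewer exceptions.

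**Theorem 1.2.** *Let $f(x)$ be the meromorphic continuation of one of the following functions, all $a_i$ and $b_j$ being rational:*

1. *${}_3F_2(1,a_1+x,a_2+x;\,b_1+x,b_2+x)$, where $b_j-a_i\notin\mathbb Z$ and $b_1+b_2-a_1-a_2>1$;*
2. *the Hurwitz zeta value $\zeta(w,x)=\sum_{k\ge0}(k+x)^{-w}$, where $w\ge2$ is an integer;*
3. *${}_3F_2(a_0,a_1,a_2;b_1,x+1)/{}_3F_2(a_0,a_1,a_2;b_1,x)$, where $a_i,\ b_1,\ b_1-a_i\notin\mathbb Z$.*

*There is a constant $C_f$ such that, for all $D\ge1$ and $Q\ge2$, at most $C_fD^3(\log Q)^2$ rational numbers $x\in[0,1)$ of denominator at most $Q$ make $f(x)$ algebraic of degree at most $D$.*

Both theorems are applications of general results on difference systems, Theorems 3.1 and 3.2. Theorem 2.1 treats all ${}_{p+1}F_p$, and Theorem 9.1 treats Mellin transforms. These are counting theorems. They do not decide any individual value, and they do not prove transcendence.

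The idea is to take a parameter as the analytic variable. Contiguous relations carry an arithmetic relation at $x$ along the whole progression $x+\mathbb Z_{\ge0}$, with exponentially growing coefficients. Far along the progression, the unknown height of the original relation becomes negligible. Many such progressions then impose too many conditions on an entire function of exponential type.

Our tools have classical models: Schneider's method [22], the interpolation determinants of Laurent [17] and Bombieri and Pila [7], and Shidlovskii's lemma [23]. Masser [19] and Besson [5] counted rational points on the graphs of $\zeta$ and $\Gamma$ with the height of the *value* bounded; no such bound is imposed here. Determinants were applied to irrationality by Zudilin [25], Brown [8] and Fauzan [13]. The closest use of them that we know is that of Fischler, Lai, Sprang and Zudilin [14]. They also work on several progressions at once and obtain non-vanishing from a difference equation.

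## 2 Contiguous and Recurrence Relations

Throughout, $K\subset\mathbb C$ is a number field of degree $d$. A *class* is a coset of $\mathbb Z$.

### 2.1 Shifting a Lower Parameter

Let $p\ge1$ and $z\in K$ with $0<|z|\le1$. Let $a_0,\dots,a_p,b_1,\dots,b_{p-1}\in q^{-1}\mathbb Z$, and put

$$
b_0:=1,\quad e_j:=1-b_j\ \ (0\le j<p),\qquad \alpha(\theta):=\prod_{i=0}^p(\theta+a_i),\quad \beta(\theta):=\prod_{j=0}^{p-1}(\theta-e_j).
$$

Put $r:=p$ if $z=1$. If $z\ne1$, put $r:=p+1$ and $e_p:=-\sum_ia_i-\sum_{j<p}e_j$. The parameters are *nonresonant of order $D$* if

$$
a_i-b_j\notin\mathbb Z\quad(0\le i\le p,\ 0\le j<p),\qquad \sum_{j=1}^{r-1}n_je_j\notin\mathbb Z \tag{2.1}
$$

for all nonzero integer vectors $(n_j)$ with $\max|n_j|\le D$. We assume this for some $D\ge1$. In particular $e_0=0,e_1,\dots,e_{p-1}$ lie in distinct classes. Define

$$
c_k:=\frac{z^k\prod_{i=0}^p(a_i)_k}{k!\prod_{j=1}^{p-1}(b_j)_k}\ne0,\qquad t_k:=\frac{c_k}{(x)_k},\qquad M_i(x):=\sum_{k\ge0}k^it_k .
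$$

Thus $M_0(x)={}_{p+1}F_p(a_0,\dots,a_p;b_1,\dots,b_{p-1},x;z)$. Since $|(x)_k|\ge(\operatorname{Re}x)_k$, each $M_i$ is holomorphic and bounded on a right half-plane.

The operator $\nabla\varphi(x):=(x-1)\{\varphi(x-1)-\varphi(x)\}$ multiplies $t_k$ by $k$, so $\nabla M_i=M_{i+1}$. With $\beta_x(\theta):=(\theta+x-1)\beta(\theta)$ we have

$$
\beta_x(k+1)\,t_{k+1}=z\,\alpha(k)\,t_k,\qquad \beta_x(0)=0. \tag{2.2}
$$

Write $\beta_x(\theta)-z\alpha(\theta)=\sum_{i=0}^rP_i(x)\theta^i$. The leading coefficient $P_r$ is $1-z$ if $z\neq1$. If $z=1$ it is $x-x_1$, where in both cases we put $x_1:=1+\sum_ia_i+\sum_{j<p}e_j$. Summing (2.2) over $k$ gives

$$
\sum_{i=0}^rP_i(x)\,\nabla^iM_0=0. \tag{2.3}
$$

Let $\Theta(x)$ be the companion matrix of $\sum_iP_i\theta^i/P_r$. The column vector $M:=(M_0,\dots,M_{r-1})^{\mathsf T}$ then satisfies

$$
M(x-1)=B(x)M(x),\qquad B(x):=I+\frac{\Theta(x)}{x-1},\qquad \det B(x)=\frac{-z\,(-1)^{r}\alpha(1-x)}{P_r(x)\,(x-1)^r}. \tag{2.4}
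$$

This continues $M$ meromorphically to $\mathbb C$. The poles of $B$ and $B^{-1}$ lie in the classes of $0,x_1,a_0,\dots,a_p$. The limit $B(\infty)$ exists. It is $I$ if $z=1$, and otherwise it is triangular with diagonal $1,\dots,1,z/(z-1)$.

### 2.2 Main Result on Hypergeometric Values

**Theorem 2.1.** *Put $\rho:=\binom{r+D}{D}$ and $\kappa:=1/(8d\rho^3+1)$. There is a constant $C=C(p,z,K,D)$ with the following property. If the parameters lie in $q^{-1}\mathbb Z$ and are nonresonant of order $D$, then $M_0(x),\dots,M_{r-1}(x)$ are finite and independent to degree $D$ over $K$ for all $x\in q^{-1}\mathbb Z$ outside at most $Cq^{1-\kappa}$ classes.*

Condition (2.1) fails for a proportion $O(1/q)$ of the parameters modulo $\mathbb Z$. The conclusion therefore holds for all but a proportion $O(q^{-\kappa})$ of the full parameter vectors. The proof is completed in §8.

## 3 Arithmetic of Difference Systems

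### 3.1 Formulation

The *house* of a finite family of algebraic numbers is the largest absolute value of a conjugate of a member. The *size* $\|X\|$ of such a family $X$ is the minimum of $\max\{\delta,\operatorname{house}(\delta X)\}$ over the positive integers $\delta$ for which $\delta X$ consists of algebraic integers. The size of a matrix is that of its entries. It is submultiplicative up to a factor depending only on the dimensions.

Consider a system

$$
F(x+1)=A(x)F(x),\qquad A\in GL_r(K(x)), \tag{3.1}
$$

and put $A_k(x):=A(x+k-1)\cdots A(x)$. A pole of $A$ or $A^{-1}$ is a *singular point*. A rational number $\xi$ is *large* if it exceeds the real parts of all singular points. For large $\xi$ put

$$
\eta(\xi):=\limsup_{k\to\infty}\frac1k\log\|A_k(\xi)\| .
$$

This depends only on the class of $\xi$, so $\eta$ is a function on $\mathbb Q/\mathbb Z$.

An entire function or vector has *type $\tau$* if it is bounded by $\exp(\tau R+o(R))$ on $|x|\le R$. We always take $\tau\ge1$. Jensen's formula gives the following fact.

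**(J)** A nonzero entire function of type $\tau$ vanishes on at most $\tau$ progressions $\xi+\mathbb Z_{\ge0}$ in distinct classes.

Let $F$ be an entire solution of (3.1). A rational class is *dependent* if $F_1(\xi),\dots,F_r(\xi)$ are linearly dependent over $K$ at one, and hence at every, large member $\xi$. If the class contains no singular point, dependence holds at all of its members or at none.

### 3.2 Main Results on Difference Systems

**Theorem 3.1.** *Let $F$ be an entire solution of (3.1) of type $\tau$ whose components are linearly independent over $K(x)$. Suppose that $\eta(\xi)\le\eta$ on $q^{-1}\mathbb Z$. Then the number of dependent classes in $q^{-1}\mathbb Z/\mathbb Z$ is at most*

$$
2^r\max\{\eta,\ 15\,\tau q^{1-\kappa}\},\qquad \kappa:=\frac1{8dr^3+1}.
$$

**Theorem 3.2.** *Let $F$ be an entire solution of (3.1) of type $\tau$ such that $F_1/F_2$ is a meromorphic function not in $\mathbb C(x)$. Let $Q\ge2$, and suppose that $\eta(\xi)\le\eta$ whenever $\xi$ has denominator at most $Q$. Consider the classes of denominator at most $Q$ at whose large members $F(\xi)$ is a complex multiple of a vector in $K_\xi^r$, for some field $K_\xi\supset K$ with $[K_\xi:\mathbb Q]\le D$. Their number is at most*

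$$
400\,D^2(\tau+D\eta)\log Q .
$$

These are proved in §4 and §5.

### 3.3 Growth and Denominators

The next two lemmas serve to verify the hypotheses.

**Lemma 3.3.** *Let $B(x)$ be a square matrix of rational functions such that $\prod_{i=1}^\nu(x-y_i)\,B(x)$ is polynomial. Suppose that $B(\infty)$ exists and has spectral radius less than $\lambda$, where $\lambda>1$. Let $M$ be holomorphic and $O(e^{\tau_0|x|})$ on a right half-plane, with $\tau_0\ge0$ and $M(x-1)=B(x)M(x)$. Then*

$$
E(x)M(x),\qquad E(x):=\prod_{i=1}^\nu\sin^2\pi(x-y_i),
$$

*extends to an entire vector of type $\tau_0+\log\lambda+2\pi\nu$.*

*Proof.* We have $M(x)=B(x+1)\cdots B(x+n)M(x+n)$. Hence the order of a pole of $M$ is at most the number of $y_i$ in its class, and $EM$ is entire.

Choose a norm in which $B(\infty)$ has operator norm less than $\lambda$. Let $x$ be at distance at least $1/(4\nu+4)$ from all the classes $y_i+\mathbb Z$. Take the least $n\ge0$ for which $x+n$ lies in the half-plane. Both $n$ and $|x+n|$ are at most $|x|+O(1)$. All but $O(1)$ of the factors $B(x+j)$ have norm at most $\lambda$, and the others are bounded. So $M(x)=O(\lambda^{|x|}e^{\tau_0|x|})$. The union of the excluded disks has components of bounded diameter, and the maximum principle extends the bound for $EM$ to them. $\square$

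As $E$ has period $1$, the vector $E\cdot(1,M)$ is again a solution of a difference system.

**Lemma 3.4.** *Let $u,v\in q^{-1}\mathbb Z$ with $v>0$. The family consisting of the numbers $1/(v+j)$ for $0\le j\le n$, and $(u+i)_j/(v+i)_j$ for $i,j\ge0$ with $i+j\le n+1$, has size at most $\exp(4n\log2q+o(n))$.*

*Proof.* We use three standard facts: $q^{2j}(y)_j/j!\in\mathbb Z$ for $y\in q^{-1}\mathbb Z$; the number $d_n:=\operatorname{lcm}(1,\dots,n)$ is $e^{n+o(n)}$; and $\binom nj$ divides $d_n$. The integer $\Lambda:=d_nq^{2n+2}(v)_{n+1}/n!$ equals $(eq^2)^ne^{o(n)}$, and

$$
\frac{\Lambda}{v+j}=\frac{d_n}{\binom nj}\cdot q^{2n+2}\cdot\frac{(v)_j}{j!}\cdot\frac{(v+j+1)_{n-j}}{(n-j)!}\in\mathbb Z .
$$

By the partial fraction expansion

$$
\frac{(j-1)!}{(y)_j}=\sum_{l=0}^{j-1}\binom{j-1}{l}\frac{(-1)^l}{y+l}, \tag{3.2}
$$

the numbers $\Lambda\,j!/(v+i)_j$ are integers too. Thus $q^{2n+2}\Lambda$ is a common denominator of the family. Its members have absolute value $n^{O(1)}$. $\square$

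## 4 Determinant Method

We prove Theorem 3.1. Put $H:=\max\{\eta,15\tau q^{1-\kappa}\}$. We show by induction on $r$ that there are at most $(2^r-1)H$ dependent classes. Note that $H$ does not increase when $r$ is lowered.

By (J), the vector $F$ vanishes at the large members of at most $\tau\le H$ classes. This settles $r=1$. Let $r\ge2$, and let $m$ be the number of the other dependent classes. It suffices to show that either $m\le H$, or some system of smaller rank, satisfying the hypotheses with the same $\tau$ and $\eta$, has at least $m/2$ dependent classes. We therefore assume $m>H$. Then $m>\eta$ and $2\tau<m\le q$.

### 4.1 The Interpolation Matrix

After translating $x$ by an integer, we may assume that all singular points have negative real part. Let $\Xi\subset[0,1)$ represent the $m$ classes. For $\xi\in\Xi$ choose a hyperplane $W_\xi\subset K^r$ whose complex span contains $F(\xi)$. Choose a basis $w_{\xi,1},\dots,w_{\xi,r-1}$ of it with integral entries, numbered so that

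$$
F(\xi)=\sum_t\lambda_{\xi,t}\,w_{\xi,t},\qquad\lambda_{\xi,1}\ne0. \tag{4.1}
$$

For $y=\xi+k$ put $W_y:=A_k(\xi)W_\xi$ and $w_{y,t}:=\delta_yA_k(\xi)w_{\xi,t}$. Here $\delta_y$ is a positive integer that makes these vectors integral, with $\delta_\xi=1$. We choose it so that both $\delta_y$ and the house of $w_{y,t}$ are at most $\exp(\eta k+o(k))$.

All these data are fixed, and an integer $n$ will tend to infinity. Put

$$
X:=\{\xi+k:\xi\in\Xi,\ 0\le k<n\},\qquad N:=mn,\qquad L:=N-\lfloor N/2r\rfloor,\qquad u_l(x):=\binom{qx}{l}.
$$

The points of $X\subset[0,n)$ are called *nodes*. Each $u_l$ takes integer values at them. Let $\mathcal M$ be the matrix with entries

$$
u_l(y)\,(w_{y,t})_j,
$$

whose rows are indexed by $y\in X$, $1\le t<r$, and whose columns are indexed by $0\le l<L$, $1\le j\le r$. Its entries are algebraic integers of $K$.

### 4.2 Zero Estimate

**Lemma 4.1.** *If $n$ is large enough and the rows of $\mathcal M$ are linearly dependent, then a system of smaller rank, satisfying the hypotheses of Theorem 3.1 with the same $\tau$ and $\eta$, has at least $m/2$ dependent classes.*

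*Proof.* A relation among the rows gives vectors $v_y\in W_y$, not all zero, with $\sum_yy^lv_y=0$ for $0\le l<L$. Write

$$
\sum_{y\in X}\frac{v_y}{x-y}=\frac{U(x)}{\prod_{y\in X}(x-y)} .
$$

The left side is $O(x^{-L-1})$ at infinity. So $U\in K[x]^r$ is nonzero, $\deg U<N/2r$, and $U(y)\in W_y$ at every node.

Define a semilinear bijection of $K(x)^r$ by $(\mathcal TV)(x):=A(x)^{-1}V(x+1)$. Let $\mathcal V$ be the $K(x)$-span of the $\mathcal T^jU$, $j\ge0$, and let $t\ge 1$ be its dimension. Then $\mathcal T\mathcal V=\mathcal V$, and $U,\dots,\mathcal T^{t-1}U$ is a basis. Let $\omega(x)$ be a common denominator of the matrices $A_j^{-1}$, $j<r$. The polynomial vectors

$$
U_j(x):=\omega(x)A_j(x)^{-1}U(x+j),\qquad 0\le j<t,
$$

have degree at most $N/2r+O(1)$, where the constant is independent of $n$. They satisfy $U_j(y)\in W_y$ at all nodes $y=\xi+k$ with $k\le n-r$.

The nonzero vector $U_0\wedge\dots\wedge U_{t-1}$ has degree at most $N/2+O(1)$. The number of $\xi\in\Xi$ for which it vanishes at all these $n-r+1$ nodes is at most $(mn/2+O(1))/(n-r+1)$. For large $n$ this is less than $(m+1)/2$, so the number is at most $m/2$. Each remaining class contains a node $y$ at which $U_0(y),\dots,U_{t-1}(y)$ are linearly independent vectors of $W_y$. Call such a node *good*. Its existence shows that $t<r$.

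The polynomial row vectors annihilating $\mathcal V$ form a direct summand of $K[x]^r$ of rank $r':=r-t$. Let the rows of $S(x)$ be a basis of it. Then $S$ has a polynomial right inverse $S^\dagger$, so $S(y)$ has rank $r'$ for every $y$. Since $\mathcal T\mathcal V=\mathcal V$, the matrix $S(x+1)A(x)$ also annihilates $\mathcal V$. Hence

$$
S(x+1)A(x)=A'(x)S(x),\qquad A'_k(x)=S(x+k)A_k(x)S^\dagger(x),
$$

for some $A'\in GL_{r'}(K(x))$ whose singular points are among those of $A$. The second formula shows that the bound $\eta$ remains valid for $A'$. The vector $F':=SF$ solves the new system and has type $\tau$. Its components are linearly independent over $K(x)$.

At a good node, $\ker S(y)$ is spanned by the $U_j(y)$, so it is contained in $W_y$. Thus $S(y)W_y$ has dimension $r'-1$, and its complex span contains $F'(y)$. The class of $y$ is therefore dependent for $F'$. $\square$

### 4.3 Analytic Estimate

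Put $h:=(9q/m)^N$. Write $u_l(x)=\sum_iu_{l,i}x^i$. For $0<l\le N\le qn$ we have

$$
\sum_i|u_{l,i}|(2n)^i\le\frac{(3qn)^l}{l!}\le\Big(\frac{3eqn}{l}\Big)^l\le\Big(\frac{3eqn}{N}\Big)^N\le h, \tag{4.2}
$$

and the bound $h$ is trivial for $l=0$. In particular $|u_l(y)|\le h$ at the nodes.

**Lemma 4.2.** *Let $g_1,\dots,g_N$ be any of the functions $u_lF_j$ with $l<L$. Then, uniformly in this choice,*

$$
\big|\det\big(g_\mu(y)\big)_{\mu\le N,\,y\in X}\big|\le h^N\exp\Big(N^2-\frac{N^2}{8r^2}\log\frac m{2\tau}+o(n^2)\Big).
$$

*Proof.* Take $R:=N/\tau$, so that $2n/R=2\tau/m<1$. By Cauchy's inequality, the $i$-th Taylor coefficient of $F_j$ is at most $e^{N+o(n)}R^{-i}$ in absolute value. Together with (4.2), this shows that the Taylor coefficients of $g_\mu$ satisfy

$$
|g_{\mu,i}|\,n^i\le h\,e^{N+o(n)}\,2^{-i}\,(2\tau/m)^{\max(i-L,0)} .
$$

By multilinearity, the determinant is the sum of $\prod_\mu g_{\mu,i_\mu}\cdot\det(y^{i_\mu})$ over all $N$-tuples of *distinct* indices $i_\mu\ge0$. Here $|\det(y^{i_\mu})|\le N!\,n^{\sum i_\mu}$. Distinctness gives

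$$
\sum_\mu\max(i_\mu-L,0)\ge\binom{N-L}{2}=\frac{N^2}{8r^2}+O(n).
$$

The products $\prod_\mu2^{-i_\mu}$ sum to at most $2^N$, and $2^NN!=e^{o(n^2)}$. $\square$

### 4.4 End of the Proof

By Lemma 4.1 we may assume that the rows of $\mathcal M$ are linearly independent for all large $n$. Let $\Delta\neq0$ be a minor of order $(r-1)N$. Since $\eta<m$, the sum of $\eta k$ over all nodes $\xi+k$ is at most $N^2/2$. As $9e^{1/2}<15$, every conjugate of $\Delta$ has absolute value at most

$$
\exp\big((r-1)N^2\log(15q/m)+o(n^2)\big). \tag{4.3}
$$

For $\Delta$ itself there is a better bound. By (4.1) and (3.1), we have $\sum_t\lambda_{\xi,t}w_{y,t}=\delta_yF(y)$ at $y=\xi+k$. So we may replace each row $(y,1)$ by the row with entries $\delta_yu_l(y)F_j(y)$, at the cost of a total factor $e^{O(n)}$.

Now take the Laplace expansion along these $N$ rows. It has $e^{O(n)}$ terms. Apply Lemma 4.2 to the minors from these rows, and the entrywise bounds to the complementary minors. We find that $|\Delta|$ is at most (4.3) multiplied by

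$$
\exp\Big(N^2-\frac{N^2}{8r^2}\log\frac m{2\tau}\Big).
$$

The norm of $\Delta$ is a nonzero integer. Taking its logarithm, dividing by $N^2$ and letting $n\to\infty$, we obtain

$$
\frac1{8r^2}\log\frac m{2\tau}\le1+d(r-1)\log\frac{15q}m\le dr\log\frac{15q}m .
$$

Thus $m\le(2\tau)^\kappa(15q)^{1-\kappa}\le H$, contrary to our assumption. This proves Theorem 3.1. $\square$

## 5 Extrapolation Method

We prove Theorem 3.2. Translate $x$ as in §4.1, and let $\Xi\subset[0,1)$ represent the classes to be counted. Put $m:=|\Xi|$ and $J:=\lceil36D^2\log Q\rceil\le38D^2\log Q$. We may assume $m>J\tau$.

For $\xi\in\Xi$ write $F(\xi)=\lambda_\xi w_\xi$, where $w_\xi\in K_\xi^r$ is integral. For $y=\xi+k$ we then have $F(y)=\lambda_\xi\delta_y^{-1}w_y$. Here $\delta_y$ is a positive integer, $w_y:=\delta_yA_k(\xi)w_\xi$ is integral, and both $\delta_y$ and the house of $w_y$ are at most $\exp(\eta k+o(k))$.

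Let $n\to\infty$, and put

$$
L:=\lceil2Dmn/J\rceil,\qquad\Lambda(k):=J\eta k+3L\log Q+4k .
$$

For integers $c_{lj}$, with $0\le l<L$ and $0\le j\le J$, define

$$
g(x):=\sum_{l,j}c_{lj}\binom xlF_1(x)^jF_2(x)^{J-j},\qquad \gamma_y:=q_y^{2L}\sum_{l,j}c_{lj}\binom yl(w_y)_1^{\,j}(w_y)_2^{\,J-j},
$$

where $q_y\le Q$ is the denominator of $y$. Then $\gamma_y$ is an algebraic integer of $K_\xi$, and

$$
\lambda_\xi^J\gamma_y=q_y^{2L}\delta_y^Jg(y). \tag{5.1}
$$

For an integer $R$ and $|x|\le R$ we have $|\binom xl|\le2^{R+l}$. So for $k\ge n$ and $0\le y<k+1$, the coefficient of $c_{lj}$ in $\gamma_y$ has house at most $\exp(\Lambda(k)+o(k))$.

Impose $\gamma_{\xi+k}=0$ for $\xi\in\Xi$ and $0\le k<n$. In fixed integral bases of the fields $K_\xi$, these are at most $Dmn$ linear equations over $\mathbb Z$ in at least $2Dmn$ unknowns. Siegel's lemma gives a nonzero solution with $\log\max|c_{lj}|\le\Lambda(n)+o(n)$.

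A meromorphic function on $\mathbb C$ that is algebraic over $\mathbb C(x)$ is rational. Hence $F_1/F_2$ is transcendental over $\mathbb C(x)$, and $g\ne0$. Since $g$ has type $J\tau<m$, fact (J) gives a least $k\ge n$ such that $g(y)\ne0$ at some point $y=\xi+k$. Then $g$ has at least $mk$ zeros in $[0,k)$. Divide by the corresponding linear factors and apply the maximum principle on $|x|\le4k+4$. This gives

$$
|g(y)|\le3^{-mk}\exp\big(2\Lambda(k)+4J\tau k+o(k)\big).
$$

By (5.1), $\gamma_y\ne0$ and $|\gamma_y|\le|g(y)|\exp(\Lambda(k)+o(k))$. The other conjugates of $\gamma_y$ are at most $\exp(2\Lambda(k)+o(k))$ in absolute value. Taking the norm yields

$$
mk\le(2D+1)\Lambda(k)+4J\tau k+o(k).
$$

By the choice of $J$ and $L$, we have $\Lambda(k)/k\le J\eta+4+m/(6D)+o(1)$. Therefore $m\le3D(J\eta+4)+m/2+4J\tau$, that is,

$$
m\le6DJ\eta+24D+8J\tau\le400D^2(\tau+D\eta)\log Q .\qquad\square
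$$

## 6 Functional Independence

We return to the notation of §2.

**Lemma 6.1.** *The functions $1,M_0,\dots,M_{r-1}$ are linearly independent over $\mathbb C(x)$.*

*Proof.* For a rational function $\varphi(k)$ without poles in $\mathbb Z_{\ge0}$, put $M[\varphi]:=\sum_{k\ge0}\varphi(k)t_k$. From $(x-1)/(x)_k=1/(x)_{k-1}-k/(x)_k$ we get

$$
(x-1)M[\varphi]=M[\mathcal X\varphi]+\text{polynomial},\qquad (\mathcal X\varphi)(k):=\frac{z\alpha(k)}{\beta(k+1)}\varphi(k+1)-k\varphi(k).
$$

A nontrivial relation would say that $\sum_{i=0}^n(x-1)^iM[\pi_i]$ is a polynomial, where the $\pi_i$ are polynomials of degree less than $r$ and $\pi_n\ne0$. Letting $x\to+\infty$ shows that a convergent factorial series $\sum_{k\ge1}\gamma_k/(x)_k$ is a polynomial only if all $\gamma_k$ vanish. Hence

$$
\sum_{i=0}^n\mathcal X^i\pi_i=0, \tag{6.1}
$$

and in particular $n\ge1$.

For a polynomial $\pi$, the poles of $\mathcal X^i\pi$ are simple and lie among the points $e_j-l$ with $0\le j<p$ and $1\le l\le i$. By induction, the residue of $\mathcal X^n\pi$ at $e_j-n$ is

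$$
\pi(e_j)\,\frac{z\alpha(e_j-1)}{\beta'(e_j)}\prod_{l=2}^n\frac{z\alpha(e_j-l)}{\beta(e_j-l+1)} .
$$

By (2.1), the factor multiplying $\pi(e_j)$ is finite and nonzero. So (6.1) forces $\pi_n(e_j)=0$ for $0\le j<p$.

If $z=1$, then $\deg\pi_n<p$ and hence $\pi_n=0$, a contradiction. If $z\ne1$, then $\deg\pi_n=p$. In this case $\mathcal X\varphi\sim(z-1)k\varphi$ as $k\to\infty$. So $\mathcal X^n\pi_n$ has degree $n+p$, while the other terms of (6.1) have smaller degree. This is again a contradiction. $\square$

Let $\mathbb F:=\mathbb C((1/x))$, and let $\sigma$ be its automorphism $x\mapsto x-1$. For every $v\in\mathbb F^\times$ we have

$$
\sigma(v)/v=1+n/x+O(x^{-2})\quad\text{for some } n\in\mathbb Z. \tag{6.2}
$$

**Lemma 6.2.** *There is $V\in GL_r(\mathbb F)$ such that $\sigma(V)^{-1}BV=\operatorname{diag}(g_0,\dots,g_{r-1})$, where $g_j=g_j(\infty)\{1+e_j'/x+O(x^{-2})\}$ with $g_j(\infty)\ne0$ and $e'_j\equiv e_j\bmod\mathbb Z$.*

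*Proof.* Formally, $\nabla x^{-e}=x^{-e}(e+O(1/x))$. So the operator in (2.3) sends $x^{-e}$ to $x^{1-e}(\beta(e)+O(1/x))$. For $0\le j<p$ we have $\beta(e_j)=0$ and $\beta(e_j+n)\ne0$ for $n\ge1$. Hence the operator annihilates a formal series $\varphi_j=x^{-e_j}(1+O(1/x))$.

Write $(\nabla^i\varphi_j)_{0\le i<r}=x^{-e_j}V_j$ with $V_j\in\mathbb F^r$. Then $BV_j=g_j\sigma(V_j)$, where $g_j:=(1-1/x)^{-e_j}$. The constant terms $(e_j^i)_i$ of the $V_j$ are linearly independent. This proves the lemma for $z=1$.

For $z\ne1$, complete the $V_j$ to a basis by a vector $V_p$, and write $BV_p=g_p\sigma(V_p)+\sum_{j<p}h_j\sigma(V_j)$. By (2.4),

$$
\det B=\frac z{z-1}\prod_{i=0}^p\Big(1-\frac{a_i}{x-1}\Big).
$$

Comparing determinants and using (6.2), we see that $g_p$ has the required form, with $g_p(\infty)=z/(z-1)\ne1$. The equations $g_p\sigma(v_j)-g_jv_j=h_j$ can therefore be solved in $\mathbb F$, coefficient by coefficient. Replace $V_p$ by $V_p+\sum_jv_jV_j$. $\square$

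**Proposition 6.3.** *If the parameters are nonresonant of order $D$, then the monomials of degree at most $D$ in $M_0,\dots,M_{r-1}$ are linearly independent over $\mathbb C(x)$.*

*Proof.* Let $\mathcal I\subset\mathbb C(x)[Z_0,\dots,Z_{r-1}]$ be the ideal of algebraic relations among the $M_i$. The field $\mathbb C(x)$ has characteristic $0$ and is algebraically closed in the field of meromorphic functions. So $\mathcal I$ remains prime after any extension of scalars.

Extend $\sigma$ to $\mathbb F[Z]$ by $\sigma Z=BZ$. By (2.4), $\mathcal I\otimes\mathbb F$ is $\sigma$-stable. In the coordinates $Y:=V^{-1}Z$ we have $\sigma Y_j=g_jY_j$.

Suppose that $\mathcal I\otimes\mathbb F$ contains a nonzero element of degree at most $D$. Choose one with the fewest monomials in $Y$, normalized as $\Phi=Y^\mu+\sum_\nu v_\nu Y^\nu$ with all $v_\nu\ne0$. Then $\sigma\Phi-g^\mu\Phi$ has fewer monomials, so it is zero. Thus $g^{\mu-\nu}=\sigma(v_\nu)/v_\nu$, and (6.2) gives $\sum_j(\mu_j-\nu_j)e_j\in\mathbb Z$. Since $e_0=0$, condition (2.1) forces $\mu_j=\nu_j$ for all $j\ge1$.

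So $\Phi$ is a monomial times a polynomial in $Y_0$. Over $\overline{\mathbb F}$ it splits into factors of degree one, and by primality one of these lies in $\mathcal I\otimes\overline{\mathbb F}$. Hence $\mathcal I$ itself contains an element of degree one, contrary to Lemma 6.1. $\square$

## 7 Denominators of Contiguous Relations

Put $A(x):=B(x+1)^{-1}$, so that $M(x+1)=A(x)M(x)$.

**Proposition 7.1.** *There is $\gamma=\gamma(p,z)$ such that $\eta(\xi)\le\gamma\log2q$ for all $\xi\in q^{-1}\mathbb Z$.*

*Proof.* For $\operatorname{Re}x$ large, put $T_l:=\sum_{k\ge0}t_k/(k+x+l)$. We have $(x)_k/(x+n)_k=(x)_n/(x+k)_n$. For $n\ge r>i$, partial fractions in $k$ therefore give

$$
M_i(x+n)=\frac{(x)_n}{(n-1)!}\sum_{l=0}^{n-1}(-1)^l\binom{n-1}l(-x-l)^i\,T_l . \tag{7.1}
$$

Divide (2.2) by $k+x+l$ and sum over $k$ (compare [14, Lemma 5.1]). The result is

$$
\sum_kt_k\frac{\beta_x(k)}{k+x+l-1}=z\sum_kt_k\frac{\alpha(k)}{k+x+l}.
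$$

The polynomial parts in $k$ of both fractions are monic of degree $p$. The first minus $z$ times the second thus has degree less than $r$. Writing this difference as $\sum_{i<r}\Pi_i(x,l)k^i$, we obtain

$$
z\alpha(-x-l)\,T_l=\beta_x(1-x-l)\,T_{l-1}+\sum_{i<r}\Pi_i(x,l)M_i(x).
$$

The $\Pi_i$ are fixed polynomials over $K$. The coefficient of $T_{l-1}$ vanishes at $l=0$, so

$$
T_l=\sum_{j=0}^l\frac{z^{j-l-1}}{\alpha(-x-j)}\cdot\frac{(j+1)_{l-j}\prod_{i=0}^{p-1}(x-b_i+j+1)_{l-j}}{\prod_{i=0}^p(x-a_i+j+1)_{l-j}}\sum_{i<r}\Pi_i(x,j)M_i(x). \tag{7.2}
$$

Together, (7.1) and (7.2) express $M(x+n)$ as a matrix of rational functions times $M(x)$. By Lemma 6.1, this matrix is $A_n(x)$.

Put $x=\xi$, taken so large in its class that $\xi>0$ and $\xi>a_i$ for all $i$. Each entry of $A_n(\xi)$ is a sum of $O(n^2)$ products. The factors of each product are:

- a binomial coefficient, which is at most $2^n$;
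- a power of $1/z$ with exponent at most $n$;
- the value of a fixed polynomial at integers of absolute value at most $n$;
- $2p+3$ numbers taken from fixed families of the kind in Lemma 3.4.

Hence $\eta(\xi)\le\log2+\log\|1/z\|+4(2p+3)\log2q$. $\square$

## 8 Back to the Original Series

*Proof of Theorem 2.1.* Apply Lemma 3.3 to (2.4), with $y_1=1$, $y_2=x_1$ and $\tau_0=0$. It shows that $E\cdot(1,M)$ is entire, of a type $\tau$ depending only on $z$.

Let $F$ be the vector of the $\rho$ monomials of degree $D$ in the components of $E\cdot(1,M)$. It has type $D\tau$, and it solves the $D$-th symmetric power of the system $\operatorname{diag}(1,A)$. For this system $\eta(\xi)\le D\gamma\log2q$, by Proposition 7.1. The components of $F$ are linearly independent by Proposition 6.3. Theorem 3.1 now bounds the number of dependent classes by $O(q^{1-\kappa})$, with a constant depending only on $p,z,K,D$. Finally, discard the at most $p+3$ classes that contain singular points or zeros of $E$. $\square$

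*Proof of Theorem 1.1.* Take $p=2$, $z=1$, $K=\mathbb Q$ and $x=b_2$. Then

$$
M_0={}_3F_2(\boldsymbol a),\qquad M_1=\frac{a_0a_1a_2}{b_1b_2}\,{}_3F_2\big(\boldsymbol a+(1,1,1;1,1)\big).
$$

By the three-term relations of Ebisu and Iwasaki [11] (recalled in [12, §§2.1 and 7.1]), there are $\lambda,\mu\in\mathbb Q(\boldsymbol a)$ with $\mu\ne0$ such that

$$
{}_3F_2(\boldsymbol a+\boldsymbol k)=\lambda(\boldsymbol a)M_0+\mu(\boldsymbol a)M_1 .
$$

Discard the points of $\Omega\cap q^{-1}\mathbb Z^5$ at which (2.1) fails, a lower parameter is an integer, $\lambda$ or $\mu$ is undefined, or $\mu$ vanishes. They lie on finitely many hypersurfaces independent of $q$, so there are $O(q^4)$ of them.

At the remaining points the relation holds, by continuation in $b_2$, and it is an invertible rational change of variables. These points lie on $O(q^4)$ lines parallel to the $b_2$-axis. By Theorem 2.1, each line carries $O(q^{1-\kappa})$ exceptions in $\Omega$. For $D=1$ we have $\rho=3$ and $\kappa=1/217$. $\square$

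*Proof of Theorem 1.2.* In each case we apply Theorem 3.2 with $K=\mathbb Q$, after multiplying by the factor $E$ of Lemma 3.3. The finitely many classes containing singular points or zeros of $E$ are discarded. It suffices to check the growth hypothesis of Lemma 3.3, the bound $\eta=O(\log Q)$, and that the ratio of the two components is not a rational function.

(1) We use the vector $(f,1)$. Here

$$
f(x)=1+R(x)f(x+1),\qquad R(x):=\frac{(x+a_1)(x+a_2)}{(x+b_1)(x+b_2)} .
$$

Put $s:=b_1+b_2-a_1-a_2-1>0$. On a right half-plane, Stirling's formula gives

$$
f(x)=O\Big(|x|^{s+1}\sum_{j\ge0}(|x|+j)^{-s-1}\Big)=O(|x|).
$$

The entries of $A_n(\xi)$ are, up to sign, sums of the products $\prod_{i=j}^{n-1}R(\xi+i)^{-1}$. So $\eta=O(\log Q)$ by Lemma 3.4.

Suppose that $f$ is rational. A pole $y$ of $f$ outside the classes of $-a_1$ and $-a_2$ would produce poles at $y-1,y-2,\dots$. A pole in one of these two classes would produce poles at $y+1,y+2,\dots$. So $f$ is a polynomial, and it is clearly nonzero. But then $(x+b_1)(x+b_2)$ divides $f(x+1)$, which contradicts $f(x)=O(|x|)$.

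(2) We again use $(f,1)$. Now $f(x)=x^{-w}+f(x+1)$, and $f$ is bounded on a right half-plane. Lemma 3.4 gives $\eta\le4w\log2Q$. The function $f$ is not rational, since it has infinitely many poles.

(3) We use $(M_0,M_1)$ with $p=2$ and $z=1$. The hypotheses follow from §2.1, Lemma 6.1 and Proposition 7.1. Since $M_0(x)=M_0(x+1)+M_1(x+1)/x$, an algebraic value of $f(x)$ makes $M(x+1)$ a complex multiple of a vector over $\mathbb Q(f(x))$. $\square$

## 9 Mellin Transforms

Theorem 3.1 is not confined to hypergeometric functions. The class of $G$-operators includes the minimal operators of $G$-functions and the Picard–Fuchs operators over $\overline{\mathbb Q}$ [1]. We use the theorem of André, Chudnovsky and Katz [2, §3] in the following form.

*A $G$-operator is Fuchsian with rational exponents. At $t=\infty$ it has a basis of solutions $(h_1(u),\dots,h_\mu(u))\,u^C$, where $u=1/t$, the $h_i$ are $G$-functions, and $C$ is a matrix over $\overline{\mathbb Q}$ with rational eigenvalues.*

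By a *Mellin integral over $K$* we mean the meromorphic continuation of

$$
I(x)=\int_{t_0}^{t_1}t^{x-1}\varphi(t)\,dt,\qquad t_0,t_1\in K\cap\mathbb R,\quad 0\le t_0<t_1 .
$$

Here $\varphi$ is an analytic solution on $(t_0,t_1)$ of a $G$-operator $\mathcal L\in K[t,d/dt]$, and the integral converges absolutely for $\operatorname{Re}x$ large.

**Theorem 9.1.** *Let $f_1,\dots,f_n$ be polynomials in Mellin integrals over $K$, with coefficients in $K(x)$, and suppose that they are linearly independent over $K(x)$. There are $C,\kappa>0$ such that, for every $q$, the numbers $f_1(x),\dots,f_n(x)$ are linearly independent over $K$ for all $x\in q^{-1}\mathbb Z$ outside at most $Cq^{1-\kappa}$ classes.*

*Proof.* First consider one integral $I$. Multiply $\mathcal L$ on the left by a high power of $(t-t_0)(t-t_1)$ and by a suitable power of $t$. We may then write $\mathcal L=\sum_{j=0}^\ell t^jP_j(t\,d/dt)$ with $P_0P_\ell\ne0$ and $\ell\ge1$. The solution $\varphi$ and its derivatives have moderate growth at the endpoints. So for $\operatorname{Re}x$ large, integration by parts produces no boundary terms, and

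$$
\sum_{j=0}^\ell P_j(-x-j)\,I(x+j)=0. \tag{9.1}
$$

As $\mathcal L$ is Fuchsian at $0$, we have $\deg P_j\le\deg P_0$. Thus Lemma 3.3 applies to $(I(x),\dots,I(x+\ell-1))$.

Next we bound $\eta$ for the companion system of (9.1). We use variation of constants; compare [15]. Let $\xi\in q^{-1}\mathbb Z$ be large, and let $(v_k)$ solve (9.1) along $\xi+k$ with initial values in $K$. The formal series $y:=\sum_{k\ge0}v_ku^{\xi+k}$ satisfies $\mathcal Ly=u^\xi w(u)$, where $w$ is a Laurent polynomial over $K$. With $\theta:=u\,d/du$, the vector $Y:=(\theta^iy)_{i<\mu}$ therefore satisfies

$$
\theta Y=GY+u^\xi w\,b,
$$

where the matrix $G$ and the vector $b$ are rational in $u$ and depend only on $\mathcal L$.

The homogeneous system has a fundamental matrix $H(u)u^C$, where the entries of $H$ are $G$-functions. Its determinant is a Wronskian, and hence an algebraic function, because the exponents are rational. By Eisenstein's theorem, the entries of $H^{-1}$ are also $G$-functions, up to a power of $u$. Write $H^{-1}Y=\sum_kZ_ku^{\xi+k}$. Then

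$$
(\xi+k-C)Z_k=\text{the coefficient of }u^k\text{ in }wH^{-1}b .
$$

For $k\le n$, the right sides have joint size $\exp(\gamma_0n+o(n))$, with $\gamma_0$ depending only on $\mathcal L$. Apart from finitely many $k$, the matrices $\xi+k-C$ are invertible, and their determinants are products of $\mu$ factors $k+v$ with $v$ rational. By Lemma 3.4, the inverses have joint size $\exp(O(n\log2q)+o(n))$. Multiplying back by $H$, we obtain $\eta(\xi)\le\gamma\log2q$, with $\gamma$ depending only on $\mathcal L$.

Now form the vector consisting of $1$ and the companion vectors of all the integrals that occur in the $f_i$. Multiply it by a periodic factor $E$ from Lemma 3.3, and let $\widetilde F$ be the vector of its monomials of a sufficiently high degree $D$. This is an entire solution of finite type of a system $\widetilde A$ with $\eta(\xi)=O(\log2q)$.

The $K(x)$-span of the components of $\widetilde F$ contains the functions $E^Df_i$. Complete these to a basis of the span and clear denominators. We get a vector $F=S\widetilde F$ with $\widetilde F=S'F$, where $S$ is a polynomial matrix and $S'$ is a rational one. The shift acts bijectively on the span, so $F$ solves a system (3.1), with

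$$
A_k(x)=S(x+k)\widetilde A_k(x)S'(x).
$$

Hence $\eta(\xi)=O(\log2q)$ for this system too. Apply Theorem 3.1. Then discard the finitely many classes containing singular points, zeros of $E$, or zeros of the denominators that were cleared. $\square$

## 10 Some Examples

**Example 10.1.** By Hölder's theorem [16], the functions $\zeta(2,x),\dots,\zeta(w,x)$ are algebraically independent over $\mathbb C(x)$. Together with $1$ they solve a system to which Lemmas 3.3 and 3.4 apply. Apply Theorem 3.1 to their monomials, as in §8. It shows that

$$
\zeta(2,a/q),\ \zeta(3,a/q),\ \dots,\ \zeta(w,a/q)
$$

are independent to degree $D$ over $K$ for all but $O(q^{1-\kappa})$ of the integers $1\le a\le q$, for some $\kappa=\kappa(w,D,K)>0$. By Theorem 1.2, each single one of them is irrational for all but $O(\log^2 2q)$ values of $a$.

**Example 10.2.** Let $u_0,\dots,u_n\in q^{-1}\mathbb Z$ lie in distinct classes, and put $g_i(x):=\Gamma(x+u_i)/\Gamma(x+u_0)$ for $1\le i\le n$. These functions are algebraically independent over $\mathbb C(x)$. Indeed, a shortest relation would make a nontrivial product $\prod_i(x+u_i)^{n_i}$ equal to $R(x+1)/R(x)$ with $R$ rational. This is impossible, since the orders of $R(x+1)/R(x)$ sum to zero on each class.

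Lemmas 3.3 and 3.4 give bounds uniform in the $u_i$, so Theorem 3.1 applies on every line in the direction $(1,\dots,1)$. Consequently, for all but a proportion $O(q^{-\kappa})$ of the tuples $(x_0,\dots,x_n)$ in $(0,1]^{n+1}\cap q^{-1}\mathbb Z^{n+1}$, the numbers $\Gamma(x_0),\dots,\Gamma(x_n)$ satisfy no nontrivial homogeneous relation of degree at most $D$ over $K$.

**Example 10.3.** The vector $F=(2^x,1)$ satisfies the hypotheses of Theorems 3.1 and 3.2, with $K=\mathbb Q$, $\tau=1$ and $\eta=\log2$. At a reduced fraction $a/q$ the value $2^{a/q}$ is algebraic of degree $q$. So some restriction on the degree is necessary in these two theorems. For $Q=D$ the number of classes counted in Theorem 3.2 has order $D^2$, so the power $D^3$ there cannot be lowered below $D^2$.
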